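\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ep}{\epsilon}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\CC}{\mathcal C}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Coexistence in the long-range Richardson model]{Coexistence at unequal rates in the long-range two-type Richardson model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two infections compete for the sites of $\Z^d$. A site $x$ of type~1 infects a vacant site $y$ at a rate comparable to $|x-y|^{-s}$, where $s\in(d,2d)$, and a site of type~2 does so at $\lambda\le1$ times that rate. For nearest-neighbor rates, H\"aggstr\"om and Pemantle conjectured that both types can grow without bound only if $\lambda=1$. We show that this fails for every $s\in(d,2d)$ and we identify the threshold. Coexistence has positive probability for all $\lambda>\lc$ and probability zero for all but countably many $\lambda<\lc$, where $\lc=\rho^\Delta\min_{r>1}\phi(r^\rho)/\phi(r)\in(0,1)$. Here $\rho:=4d(s-d)/s^2$ and $\phi(r)(\log r)^\Delta$, with $\phi$ log-log-periodic, is the time a single infection needs to travel distance~$r$. The oscillations of $\phi$ do affect the threshold: for spread-out rates, $\lc$ tends to an explicit limit that is in general smaller than~$\rho^\Delta$.
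\end{abstract}

\maketitle

\section{Introduction and results}
\noindent
When two infections compete for space, can both grow forever? The standard setting for this question is the two-type Richardson model of H\"aggstr\"om and Pemantle~\cite{HP1}. There each type spreads to the vacant nearest neighbors in $\Z^d$ at its own rate, and an infected site keeps its type. For equal rates and $d\ge2$, both types survive with positive probability (\cite{HP1}, Garet and Marchand~\cite{GM}, Hoffman~\cite{Hoffman}). H\"aggstr\"om and Pemantle conjectured that this never happens for unequal rates, and proved it for all but countably many ratios of the rates~\cite{HP2}. Deijfen, H\"aggstr\"om and Bagley~\cite{DHB} obtained a similar result for a continuum model, and Amir, Elboim and Kozma~\cite{AEK} have recently announced a proof of the conjecture. See Deijfen and H\"aggstr\"om~\cite{DH2} for a survey.

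This paper treats the same question for infections that can jump. Write $|\cdot|$ for the $\ell^\infty$-norm and let $J\colon\Z^d\to[0,\infty)$ satisfy $J(0)=0$, $J(x)=J(-x)$, $\sum_xJ(x)=1$ and
\begin{equation}\label{E:J}
\forall x\ne0\colon\quad c_0|x|^{-s}\le J(x)\le C_0|x|^{-s}
\end{equation}
for some $s>d$, $c_0>0$ and $C_0\ge1$. Put $\lambda_1:=1$ and $\lambda_2:=\lambda\in(0,1]$. The state at time $t$ is a pair of disjoint finite sets $\xi^1_t,\xi^2_t\subseteq\Z^d$. The sites of $\xi_t:=\xi^1_t\cup\xi^2_t$ are \emph{occupied} and the others are \emph{vacant}. A vacant site $y$ joins $\xi^i_t$ at rate
\[
\lambda_i\sum_{x\in\xi^i_t}J(y-x),
\]
and there are no other transitions. \emph{Coexistence} is the event $\CC$ that $\xi^i_\infty:=\bigcup_t\xi^i_t$ is infinite for both $i=1,2$.

With a single type this is long-range first-passage percolation. Let $T(x)$ be the time at which $x$ is infected when $\xi^1_0=\{0\}$ and $\xi^2_0=\emptyset$. For power-law rates, Chatterjee and Dey~\cite{CD} found the following regimes:
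\begin{enumerate}
\item[(1)] $d<s<2d$, where $T(x)=(\log|x|)^{\Delta+o(1)}$ with $\Delta:=1/\log_2(2d/s)$,
\item[(2)] $s=2d$, where $\log T(x)$ is of order $\sqrt{\log|x|}$,
\item[(3)] $2d<s<2d+1$, where $T(x)=|x|^{s-2d+o(1)}$,
\item[(4)] $s>2d+1$, where $T(x)$ grows linearly.
\end{enumerate}
Competition with non-summable rates, $s<d$, has been analyzed on large tori by Lodewijks and Maitra~\cite{LM}. We know of no earlier result that decides coexistence at unequal rates in regime~(1), which is our subject. We abbreviate
\begin{equation}\label{E:par}
\gamma:=\frac s{2d},\qquad\kappa:=2\gamma-1=\frac{s-d}d,\qquad\rho:=\frac\kappa{\gamma^2}=1-\Bigl(\frac1\gamma-1\Bigr)^2.
\end{equation}
All three numbers lie in $(0,1)$, and $\gamma^\Delta=1/2$.

To compare two infections whose speeds differ by a constant factor we need $T(x)$ up to a factor $1+o(1)$. For the graph distance in long-range percolation such asymptotics are due to Biskup and Lin~\cite{BL} and Biskup and Krieger~\cite{BK}. As a preliminary, we record the counterpart for the present model.

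\begin{theorem}\label{thm-1}
Let $d\ge1$ and $s\in(d,2d)$. There is a continuous $\phi\colon(1,\infty)\to(0,\infty)$, depending on $J$, such that $\phi(r^\gamma)=\phi(r)$ for all $r>1$, the map $u\mapsto\phi(\e^u)u^\Delta$ is convex, and
\[
\frac{T(x)}{\phi(|x|)(\log|x|)^\Delta}\,\underset{|x|\to\infty}{\overset P\longrightarrow}\,1.
\]
\end{theorem}

Our main result is that the slower type can survive, and that $\phi$ determines how slow it may be.

\begin{theorem}\label{thm-2}
Let $d\ge1$ and $s\in(d,2d)$, and set
\begin{equation}\label{E:lc}
\lc:=\rho^\Delta\min_{r>1}\frac{\phi(r^\rho)}{\phi(r)}.
\end{equation}
Write $P_x$ for the law of the process started from $\xi^1_0=\{0\}$ and $\xi^2_0=\{x\}$.
\begin{enumerate}
\item[(1)] If $\lc<\lambda\le1$, then $P(\CC)>0$ for every initial state containing both types, and $P_x(\CC)\to1$ as $|x|\to\infty$.
\item[(2)] If $\lambda<\lc$, then $P_x(\CC)\to0$ as $|x|\to\infty$. Moreover, there is an at most countable set $\Sigma$ such that $P(\CC)=0$ for all $\lambda\in(0,\lc)\smallsetminus\Sigma$ and every initial state.
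\end{enumerate}
\end{theorem}

Although $\phi$ is not explicit, convexity confines $\lc$ to a short interval. Let $L_\infty$ be the function that equals $u^\Delta$ when $u$ is an integer power of $\gamma$ and is affine between consecutive powers.

\begin{corollary}\label{cor}
For every $J$ as above,
\[
\max\Bigl\{\frac{2(s-d)}s,\,\frac1{L_\infty(1/\rho)}\Bigr\}\le\lc\le\rho^\Delta<1.
\]
In particular, coexistence at unequal rates occurs for all $s\in(d,2d)$. The threshold tends to $0$ as $s\downarrow d$ and to $1$ as $s\uparrow2d$.
\end{corollary}

For $s=3d/2$ this reads $8/11\le\lc<0.753$. The upper bound would be the exact value if $\phi$ were constant. Biskup and Krieger~\cite{BK} showed that the corresponding function in long-range percolation is not constant when long edges are abundant. The same effect is present here, and it moves $\lc$ to the other end of the interval.

\begin{theorem}\label{thm-3}
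Let $J(x)$ be proportional to $\min\{1,(R/|x|)^s\}$ for $x\ne0$. Then
\[
\lc\,\underset{R\to\infty}\longrightarrow\,\frac1{L_\infty(1/\rho)}.
\]
The limit is strictly less than $\rho^\Delta$ unless $\rho$ is an integer power of $\gamma$.
\end{theorem}

\section{Main ideas, connections and open questions}
\noindent
We first explain where \eqref{E:lc} comes from and prove two deterministic lemmas for later use. We then discuss related work and the cases left open.

\subsection{Heuristics for the threshold}
It is convenient to measure distances on a logarithmic scale, so that $L(u):=\phi(\e^u)u^\Delta$ is the time needed to reach distance $\e^u$. Only the following properties of $L$ will matter.

\begin{definition}
A \emph{scale function} is an increasing convex bijection $L$ of $[0,\infty)$ with $L(\gamma u)=\frac12L(u)$. We write $v:=L^{-1}$ and $\lc(L):=\min_{u>0}L(\rho u)/L(u)$.
\end{definition}

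Thus $v$ is concave and $v(2t)=v(t)/\gamma$. The argument in the next two paragraphs is only heuristic.

At time $t$ the fast type fills a ball of radius about $\e^{v(t)}$ and is sparse outside it. A set of $\e^{dm}$ sites places about $\e^{d(m-\kappa u)}$ offspring per unit time at distance $\e^u$. Suppose that at time $t$ the slow type founds a colony just beyond distance $\e^{v(2t)}$. The colony is undisturbed until time $2t$, when it has $\e^{dv(\lambda t)}$ sites. To repeat the maneuver it must then place an offspring beyond distance $\e^{v(4t)}$. This is possible if
\begin{equation}\label{E:crit}
v(\lambda t)>\kappa\,v(4t)=\rho\,v(t).
\end{equation}
Condition \eqref{E:crit} is invariant under $t\mapsto2t$, so one value of $t$ suffices, and such a value exists exactly when $\lambda>\lc(L)$. The slow type is free to choose its phase, which is why a minimum over the period of $\phi$ appears in \eqref{E:lc}. Concavity of $v$ shows that no other schedule does better.

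There remains the possibility that the slow type fills space while the fast type survives in small colonies. This scenario is unstable. A slightly larger colony jumps farther, so the next one has more time to grow, and the advantage increases faster than the time scale does. The second lemma below makes this precise.

\begin{lemma}\label{L:scale}
Let $L$ be a scale function. Then $L(u)/u^\Delta$ is bounded away from $0$ and $\infty$, and $L((1+x)u)=(1+O(|x|))L(u)$ uniformly in $u>0$ and $|x|\le1/2$. Moreover,
\begin{equation}\label{E:conc}
\forall\tau\in[0,t]\colon\quad v(\tau)+v(t-\tau)\le2\gamma\,v(t)
\end{equation}
and
\begin{equation}\label{E:bounds}
\max\Bigl\{\frac\kappa\gamma,\,\frac1{L_\infty(1/\rho)}\Bigr\}\le\lc(L)\le\rho^\Delta.
\end{equation}
\end{lemma}

\begin{proof}
The function $L(u)/u^\Delta$ is positive, locally Lipschitz and invariant under $u\mapsto\gamma u$, which gives the first sentence. Concavity bounds the left side of \eqref{E:conc} by $2v(t/2)=2\gamma v(t)$. Evaluating $L(\rho u)/L(u)$ at a maximizer of $L(u)/u^\Delta$ gives $\lc(L)\le\rho^\Delta$. The convex function $x\mapsto L(xu)/L(u)$ agrees with $L_\infty$ at the powers of $\gamma$, so it is at most $L_\infty$. Taking $x=1/\rho$ gives $\lc(L)\ge1/L_\infty(1/\rho)$. Finally, comparing the slopes of $L$ over $[\rho u,u]$ and $[u,u/\gamma]$ and using \eqref{E:par},
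\[
L(u)-L(\rho u)\le\frac{1-\rho}{1/\gamma-1}L(u)=\Bigl(\frac1\gamma-1\Bigr)L(u).
\]
Hence $\lc(L)\ge2-1/\gamma=\kappa/\gamma$.
\end{proof}

In view of Theorem~\ref{thm-1}, this proves Corollary~\ref{cor}.

\begin{lemma}\label{L:unstable}
Let $L$ be a scale function, let $\beta\ge1$ and $\delta>0$, and let the integer $N$ satisfy $\rho^{-N}\delta\ge1+\delta$. Suppose that $0<x_0\le\dots\le x_N$ and $b_0,\dots,b_N\ge0$ obey, for all $k<N$,
\begin{equation}\label{E:chain}
b_k\ge\kappa v(x_{k+1})\quad\text{and}\quad b_{k+1}\le b_k-\kappa v(x_{k+1})+v\bigl(\beta(x_{k+1}-x_k)\bigr).
\end{equation}
Then there are $K\in\{0,\dots,N\}$ and $x_0=Y_{-1}<Y_0<\dots<Y_K=2Y_{K-1}$ such that $Y_0\le(1+\delta)L(b_0/\kappa)$ and, for $0\le k<K$,
\[
Y_{k+1}\le2Y_k\quad\text{and}\quad\kappa v(Y_{k+1})\le v\bigl(\beta(Y_k-Y_{k-1})\bigr).
\]
\end{lemma}

\begin{proof}
Put $h(b):=L(b/\kappa)$ and $G(x):=h(v(x))=4L(v(x)/\rho)$. By convexity of $L$,
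\begin{equation}\label{E:G}
\forall x'\ge x\ge0\colon\quad G(x')-G(x)\ge\frac4\rho(x'-x).
\end{equation}
In particular, $G(x)\ge4x$. Let $y_k:=h(b_k)$, so that $y_k\ge x_{k+1}\ge x_k$ for $k<N$. Define $Y_{-1}:=x_0$, $Y_0:=(1+\delta)y_0$ and $Y_{k+1}:=G(\beta(Y_k-Y_{k-1}))$. Stop at the first $K$ with $Y_K\ge2Y_{K-1}$, and lower $Y_K$ to $2Y_{K-1}$. We must show that the sequence increases and stops by step~$N$.

Write $p_k:=Y_{k-1}-x_k$ and $q_k:=Y_k-y_k$. We claim that, for all $k\le N$ before the stop,
\begin{equation}\label{E:pq}
q_k\ge2p_k\ge0\quad\text{and}\quad q_k\ge(2/\rho)^k\delta y_0.
\end{equation}
This holds for $k=0$. Assume it for some $k<N$. Then $Y_k-Y_{k-1}=y_k-x_k+q_k-p_k>0$, so $Y_{k+1}$ is defined. Suppose that $Y_{k+1}<2Y_k$ and put $y^\star:=G(\beta(y_k-x_k))$. By \eqref{E:G},
\begin{equation}\label{E:gain}
Y_{k+1}-y^\star\ge\frac4\rho(q_k-p_k)\ge\frac2\rho q_k.
\end{equation}
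Hence $y^\star<2Y_k-2q_k=2y_k$, and so $\beta(y_k-x_k)<y_k/2$.

For $x\in(x_k,y_k)$ write $a:=\beta(x-x_k)$ and $F(x):=b_k-\kappa v(x)+v(a)$. The last inequality gives $x\ge2a$. Also $F(x)\ge v(a)$, so $h(F(x))\ge G(a)\ge4a$. With primes denoting right derivatives we have $v'(2a)=v'(a)/(2\gamma)$. Therefore
\[
F'(x)\ge v'(a)-\kappa v'(2a)=\frac{v'(a)}{2\gamma}\quad\text{and}\quad(h\circ F)'(x)\ge\frac{F'(x)}{\kappa v'(4a)}\ge\frac{2\gamma}\kappa>2.
\]
Extend $F$ continuously to $[x_k,y_k]$. Since $h(F(y_k))=y^\star$ and $h(F(x_{k+1}))\ge y_{k+1}$, we get $y^\star-y_{k+1}\ge2(y_k-x_{k+1})$. Adding \eqref{E:gain},
\[
q_{k+1}\ge\frac2\rho q_k+2(y_k-x_{k+1}),\quad\text{while}\quad p_{k+1}=q_k+(y_k-x_{k+1}).
\]
This proves \eqref{E:pq} for $k+1$. If there were no stop by step $N$, then $q_N\le Y_N<2^N(1+\delta)y_0$, contradicting \eqref{E:pq} and the choice of $N$.
\end{proof}

\subsection{Remarks and connections}\

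\smallskip\noindent
(1) \textsl{Origin of the methods}: The idea of extracting a convex, log-periodic scale function from a two-term subadditive inequality along doubly exponential scales comes from \cite{BL,BK}. It builds on the dyadic structure of optimal paths found by Biskup~\cite{B1}. The piecewise affine limit behind Theorem~\ref{thm-3} is the one discovered in~\cite{BK}. Cutting a path at a long edge goes back to Trapman~\cite{Trapman}, and was used in~\cite{B2} and, for the present process, in~\cite{CD}. The picture of a filled core surrounded by satellite colonies is that of Hallatschek and Fisher~\cite{HF}. The countability of $\Sigma$ is obtained by coupling all values of $\lambda$, as in~\cite{HP2}.

\smallskip\noindent
(2) \textsl{The remaining values of $\lambda$}: We do not decide the case $\lambda=\lc$, which should depend on lower-order terms in Theorem~\ref{thm-1}. We also do not prove that $\Sigma$ is empty, although we expect it. By Proposition~\ref{P:dies} below, coexistence at any $\lambda<\lc$ would require the \emph{fast} type to hold at most $(\#\xi_t)^{\kappa/\gamma+o(1)}$ sites at time $t$, where $\kappa/\gamma<1$.

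\smallskip\noindent
(3) \textsl{Faster decay}: Corollary~\ref{cor} suggests that unequal rates exclude coexistence for all $s\ge2d$. Our arguments do not cover this range.

\smallskip\noindent
(4) \textsl{Related models}: Coexistence at unequal rates is known on specially constructed graphs (Deijfen and H\"aggstr\"om~\cite{DH1}). Here it occurs for translation-invariant rates on $\Z^d$ with subexponential growth of the infected set. Competition of equally fit types under long-range dispersal has been studied by simulations and scaling arguments by Paulose and Hallatschek~\cite{PH}.

\section{Proof of Theorem~\ref{thm-1}}
\noindent
Fix $d$, $s\in(d,2d)$ and $J$. We write $\#A$ for the cardinality of $A$ and put
\[
Q(z,u):=\{x\in\Z^d\colon|x-z|\le\e^u\},\qquad m_i(t):=\tfrac1d\log\#\xi^i_t.
\]
Note that $\e^{du}\le\#Q(z,u)\le3^d\e^{du}$ for $u\ge0$. If $i$ is a type, then $\bar\imath:=3-i$ is the other one. Positive constants $c,C$ may change from line to line.

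\subsection{Graphical construction}
We use the construction of Harris~\cite{Harris}. Each ordered pair $(x,y)$ carries an independent Poisson process of \emph{arrows} of rate $J(y-x)$, with \emph{tail} $x$, \emph{head} $y$ and length $|x-y|$. Every arrow has an independent uniform label in $[0,1]$, and is a \emph{$\lambda$-arrow} if the label is at most $\lambda$. A $\lambda_i$-arrow whose tail has type $i$ passes that type to its head if the head is vacant. This couples all values of~$\lambda$.

A \emph{path} from $(x,t)$ to $(y,t')$ is a possibly empty sequence of consecutive arrows leading from $x$ to $y$ at increasing times in $(t,t']$. A \emph{$\lambda$-path} uses only $\lambda$-arrows. The expected number of paths with $k$ arrows from a given site in time $t$ is $t^k/k!$. So only finitely many arrows matter in bounded time, and
\begin{equation}\label{E:hops}
\forall k\ge8t\colon\quad E\,\#\{\text{paths from }(0,0)\text{ in }(0,t]\text{ with at least $k$ arrows}\}\le2\e^{-k}.
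\end{equation}
Let $B_t$ be the set of sites reached from $(0,0)$ by time $t$, so that $B_t=\{x\colon T(x)\le t\}$. Put
\[
V(t):=E\,\#B_t\le\e^t,\qquad f(t):=\tfrac1d\log V(t).
\]
By time reversal, the set of $x$ with a path from $(x,0)$ to $(y,t)$ has the law of $y+B_t$. Let $\Gamma^i_t$ be the set reached by time $t$ along $\lambda_i$-paths from $\xi^i_0$. Then
\begin{equation}\label{E:Gamma}
\xi^i_t\subseteq\Gamma^i_t\quad\text{and}\quad E\,\#\Gamma^i_t\le\#\xi^i_0\,V(\lambda_it).
\end{equation}

\begin{lemma}\label{L:mono}
Let $\xi$ and $\wt\xi$ have the same initial state.
\begin{enumerate}
\item[(1)] If $\wt\xi$ has a larger value of $\lambda$, then $\wt\xi^1_t\subseteq\xi^1_t$ and $\xi^2_t\subseteq\wt\xi^2_t$.
\item[(2)] If $\wt\xi$ has the same $\lambda$ but ignores some arrows with tails in $\xi^i_0$, then $\wt\xi^i_t\subseteq\xi^i_t$ and $\xi^{\bar\imath}_t\subseteq\wt\xi^{\bar\imath}_t$. For $i=1$ we also have $\wt\xi_t\subseteq\xi_t$.
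\end{enumerate}
\end{lemma}

\begin{proof}
Put $i:=1$ in case (1). We check that every arrow preserves the inclusions. Suppose its head acquires type $i$ in $\wt\xi$. Then in $\xi$ the tail has type $i$, the arrow is available to it, and the head is not of type $\bar\imath$. So afterwards the head has type $i$ in $\xi$ too. The second inclusion is symmetric. For the last claim, if the head acquires type~2 in $\wt\xi$, then the arrow is a $\lambda$-arrow and its tail is occupied in $\xi$. Both types can use such an arrow.
\end{proof}

\subsection{Subadditivity and the mean volume}
We start with a bound of the correct order.

\begin{lemma}\label{L:crude}
For all $u\ge1$, $x\in Q(0,u)$ and $t>0$ we have $P(T(x)>t)\le\e^{Cu^\Delta-c_0t/2}$.
\end{lemma}

\begin{proof}
Let $M_n$ be the maximum, over starting sites, of $E\e^{c_0F/2}$, where $F$ is the time needed to cover a cube of side $2^n$ by paths inside it. Until the cube is covered, new sites are added at rate at least $c_0$, so $M_n<\infty$.

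Let $n':=\lfloor n/\gamma\rfloor$ and split a cube of side $2^{n'}$ into cubes of side $2^n$. Arrows from one small cube to another occur at rate at least $c_02^{2dn-sn'}\ge c_0$. First cover the small cube of the starting site. Then, for each other small cube, wait for an arrow into it from the first one and cover it from the head of that arrow. Bounding a maximum by a sum and using the strong Markov property,
\[
M_{n'}\le2^{dn'+1}M_n^2.
\]
Take $n_0>\gamma/(1-\gamma)$ and $n_{k+1}:=\lfloor n_k/\gamma\rfloor$, so that $n_k$ is of order $\gamma^{-k}$. Since $2\gamma>1$, iteration gives $\log M_{n_k}\le C2^k\le Cn_k^\Delta$. The sites $0$ and $x$ lie in a common cube of side $2^{n_k}$ with $n_k\le Cu$, and Markov's inequality gives the claim.
\end{proof}

\begin{proposition}\label{P:mean}
There is a scale function $L$ such that $f(t)/v(t)\to1$ as $t\to\infty$. Moreover, let $\wt B_w$ be the set reached from $(0,0)$ by time $L(w)$ along paths in $Q(0,w)$ with at most $8L(w)$ arrows. Then
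\begin{equation}\label{E:restr}
E\,\#\wt B_w=\e^{dw(1+o(1))},\qquad w\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: The subadditive inequality.} Let $t,r\ge1$ and
\[
H(t):=C_0\max_{0\le\tau\le t}V(\tau)V(t-\tau).
\]
Let $p_t(x,r)$ be the probability that some path from $(0,0)$ to $(x,t)$ visits a site of norm at least $r$. Put $k:=8t+s\log r$. Such a path has at least $k$ arrows or contains an arrow of length at least $r/k$. The arrows before and after a given time are independent, so by the Mecke formula the second alternative has probability at most
\[
\int_0^t\sum_{|z-z'|\ge r/k}P(z\in B_\tau)\,J(z'-z)\,P(x-z'\in B_{t-\tau})\,\mathrm d\tau\le t\,(k/r)^sH(t).
\]
With \eqref{E:hops} this gives
\begin{equation}\label{E:tail}
p_t(x,r)\le C(t+\log r)^{s+1}H(t)\,r^{-s}.
\end{equation}
Since $p_t(x,r)=p_t(x,|x|)$ for $|x|\ge r$, summation yields
\begin{equation}\label{E:tailsum}
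\sum_xp_t(x,r)\le C(t+\log r)^{s+1}H(t)\,r^{d-s}.
\end{equation}
Now $V(t)\le(3r)^d+\sum_xp_t(x,r)$. Choosing $r:=H(t)^{1/s}$ we get
\[
V(t)\le C(t+\log C_0)^{s+1}H(t)^{d/s}.
\]
Let $\bar f$ be the least concave majorant of $f$ on $[0,\infty)$. Then $0\le\bar f(t)\le t/d$ and $H(t)\le C_0\e^{2d\bar f(t/2)}$. Hence, for all $t\ge0$,
\begin{equation}\label{E:subadd}
\bar f(t)\le\gamma^{-1}\bar f(t/2)+\tfrac1s\log C_0+C\log(2+t+\log C_0),
\end{equation}
because the right side is concave and dominates $f$. In this step $C$ depends only on $d$ and~$s$.

\smallskip
\textit{Step 2: The limit.} By \eqref{E:subadd}, the sequence $\gamma^n\bar f(2^nt)$ is non-increasing up to summable errors. So
\begin{equation}\label{E:v}
v(t):=\lim_{n\to\infty}\gamma^n\bar f(2^nt)
\end{equation}
exists, is concave and obeys $v(2t)=v(t)/\gamma$. Lemma~\ref{L:crude} gives $f(t)\ge ct^{1/\Delta}$ for large $t$, so $v>0$ on $(0,\infty)$. Thus $L:=v^{-1}$ is a scale function. By concavity the limit \eqref{E:v} is uniform on $[1,2]$, so $\bar f(t)/v(t)\to1$ and
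\begin{equation}\label{E:H}
H(t)\le\e^{sv(t)(1+o(1))}.
\end{equation}
By \eqref{E:tailsum}, for each $\ep>0$ we then have
\begin{equation}\label{E:local}
\sum_xp_t\bigl(x,\e^{(1+\ep)v(t)}\bigr)\le\e^{dv(t)(1-\kappa\ep+o(1))}.
\end{equation}
Consider a sequence of times along which $f(t)/v(t)\to1$. By \eqref{E:local}, the number of sites of $B_t$ in $Q(0,(1+\ep)v(t))$ has mean $\e^{dv(t)(1+o(1))}$. It never exceeds $3^d\e^{d(1+\ep)v(t)}$. So, eventually along the sequence,
\begin{equation}\label{E:PZ}
P\Bigl(\#\bigl[B_t\cap Q(0,(1+\ep)v(t))\bigr]\ge\e^{d(1-\ep)v(t)}\Bigr)\ge\e^{-2d\ep v(t)}.
\end{equation}

\smallskip
\textit{Step 3: Removing the majorant.} Call $t>0$ \emph{good} if there are $t_n\to t$ with $\gamma^nf(2^nt_n)\to v(t)$. If $t$ is good, then so is $t/2$. As $f$ is continuous, $\bar f$ is affine on every open interval on which $f<\bar f$. Hence $t$ is good unless $v$ is affine in a neighborhood of~$t$.

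Next let $a<b$ be good, with sequences $a_n$ and $b_n$, and let $v$ be affine on $[a,b]$. We show that $a+b$ is good. Put $\tau:=2^na_n$, $\tau':=2^nb_n$ and $u:=\gamma^{-n}v(a+b)$. Then $v(\tau)+v(\tau')=(2\gamma+o(1))u$. For small $\ep$ and large $n$, both $(1+\ep)v(\tau)$ and $(1+\ep)v(\tau')$ are less than $(1-2\ep)u$.

Fix $y\in Q(0,(1-2\ep)u)$. Apply \eqref{E:PZ} to $B_\tau$ and, independently, to the set of $x$ with a path from $(x,\tau+1)$ to $(y,\tau+1+\tau')$. Both events occur with probability at least $\e^{-4d\ep u}$. In that case the two sets intersect, or arrows from the first to the second occur during $(\tau,\tau+1]$ at rate at least
\[
c\,\e^{d(1-\ep)(v(\tau)+v(\tau'))-s(1-2\ep)u}=\e^{s\ep u(1+o(1))}.
\]
Summing over $y$ gives $V(\tau+\tau'+1)\ge\frac12\e^{d(1-6\ep)u}$ for large $n$. So $a+b$ is good, and then so is $(a+b)/2$.

Since $v(t)$ is of order $t^{1/\Delta}$ and $\Delta>1$, the maximal intervals on which $v$ is affine are compact subsets of $(0,\infty)$. Their endpoints are good, so by repeated bisection good points are dense in $(0,\infty)$. Monotonicity of $f$ and continuity of $v$ now give $\gamma^nf(2^nt)\to v(t)$ uniformly on $[1,2]$, which means $f(t)/v(t)\to1$. Finally, \eqref{E:restr} follows from \eqref{E:hops} and \eqref{E:local} with $t:=L(w/(1+\ep))$, on letting $\ep\downarrow0$.
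\end{proof}

From now on $L$ and $v$ denote the functions from Proposition~\ref{P:mean}.

\subsection{Seeding new colonies}
The next proposition says that a large population founds many colonies, and that these grow at full speed unless the region is crowded. We state it for two types, since it also drives the proof of Theorem~\ref{thm-2}.

\begin{proposition}\label{P:seed}
Fix $\lambda$ and $\ep>0$. There is $c>0$ such that the following holds for all large $u$, all $\nu\ge\ep u$ and $w\ge0$ with $\nu+w\le u$, both types $i$ and every initial state. Assume one of the following:
\begin{enumerate}
\item[(I)] $S\subseteq\xi^i_0$, $\#S\ge\e^{d(\nu+\kappa u)}$ and $\Lambda$ is the set of sites within distance $2\e^u$ of $S$;
\item[(II)] $\#[\xi^i_0\cap Q(z,u/\gamma+2)]\ge\e^{d(\nu+u)}$ and $\Lambda=Q(z,u)$.
\end{enumerate}
Let $\tau:=1+L(w)/\lambda_i$. Then, outside an event of probability at most $\exp\{-\e^{cu}\}$, at least one of the following occurs:
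\begin{enumerate}
\item[(A)] $\#(\xi^i_\tau\cap\Lambda)\ge\e^{d(\nu+w-\ep u)}$;
\item[(B)] $\#\Gamma^{\bar\imath}_\tau\ge\e^{d(1-\ep)u}$ and, if $i=1$, also $\#(\xi_\tau\cap\Lambda)\ge\e^{d(1-\ep)u}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (I), shrink $S$ to $\lceil\e^{d(\nu+\kappa u)}\rceil$ sites, keeping $\Lambda$, and put $q(x):=\e^{-su}\#[S\cap Q(x,u)]$. In case (II), put $q:=\e^{d(\nu-u)}1_{Q(z,u-1)}$. In both cases $Q(x,w)\subseteq\Lambda$ whenever $q(x)>0$, and
\begin{equation}\label{E:q}
\max q\le2\e^{d(\nu-u)}\le2\e^{-dw},\qquad\sum_xq(x)\ge c\,\e^{d\nu}.
\end{equation}
Moreover, $\sum_{x'\in\xi^i_0}J(x-x')\ge c\,q(x)$ for every $x\notin\xi_0$.

Let $\wt\xi$ be the process that ignores all arrows in $(0,1]$ with tails in $\xi^i_0$, and let $O:=\wt\xi_\tau$. Suppose that $\#(O\cap\Lambda)>2\e^{d(1-\ep)u}$. Then one of the types of $\wt\xi_\tau$ has $\e^{d(1-\ep)u}$ sites in $\Lambda$. By Lemma~\ref{L:mono}(2) and $\wt\xi^{\bar\imath}_\tau\subseteq\Gamma^{\bar\imath}_\tau$, we get (A) if this type is $i$ and (B) otherwise.

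So condition on a value of $O$ with $\#(O\cap\Lambda)\le2\e^{d(1-\ep)u}$. The event that $O$ equals a given set depends only on the non-ignored arrows with tails in that set. The ignored arrows and the arrows with tails outside $O$ therefore keep their original law.

Let $X_x$ be the number of sites reached from $(x,1)$ by time $\tau$ along $\lambda_i$-paths in $Q(x,w)\smallsetminus O$, with $X_x:=0$ for $x\in O$. To bound its conditional mean, take an independent copy of $\wt B_w$ and fix, for each $y\in\wt B_w$, a path $\pi_y$ to $y$ as in the definition of $\wt B_w$. By translation invariance,
\[
EX_x\ge E\sum_{y\in\wt B_w}\Bigl(1-\sum_{y'\in\pi_y}1_{\{x+y'\in O\}}\Bigr).
\]
Each $\pi_y$ visits at most $8L(u)+1\le Cu^\Delta$ sites. By \eqref{E:q} and \eqref{E:restr}, for large $u$,
\begin{equation}\label{E:meanX}
\sum_xq(x)EX_x\ge E\,\#\wt B_w\Bigl(\sum_xq(x)-Cu^\Delta\,\#(O\cap\Lambda)\max q\Bigr)\ge c\,\e^{d(\nu+w-\ep u/2)}.
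\end{equation}
(For $w\le\ep u/2$ we used only $\#\wt B_w\ge1$.)

The sites $x\notin O$ are heads of ignored $\lambda_i$-arrows independently, with probabilities at least $c_1q(x)$ for some $c_1\in(0,1/4)$. Thin these events so that the probabilities are exactly $c_1q(x)$, and call the remaining sites \emph{seeds}. By Lemma~\ref{L:mono}(2), no site outside $O$ has type $\bar\imath$ in $\xi_\tau$. So, if $x$ is a seed, all sites counted by $X_x$ lie in $\xi^i_\tau\cap\Lambda$.

Tile $\Z^d$ by cubic cells of side $\lfloor\e^w\rfloor$. For a cell $D$ let $Z_D:=X_x$ if $x$ is the only seed in $D$, and $Z_D:=0$ otherwise. The mean number of seeds in a cell is at most $1/2$, so $EZ_D\ge\frac12c_1\sum_{x\in D}q(x)EX_x$. Sort the cells into $3^d$ classes according to their positions modulo~$3$. Sites $x$ in different cells of one class have disjoint cubes $Q(x,w)$. Within a class, the $Z_D$ are thus independent and count disjoint sets of sites. They are bounded by $M:=3^d\e^{dw}$, and by \eqref{E:meanX} some class has total mean $\mu\ge c\,\e^{d(\nu+w-\ep u/2)}$. By Chernoff's bound, the sum over this class is less than $\mu/2$ with probability at most
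\[
\e^{-\mu/(8M)}\le\exp\{-c\,\e^{d\ep u/2}\}.
\]
Otherwise (A) holds, provided $u$ is large.
\end{proof}

\subsection{Passage times}
We can now upgrade the bound on the mean volume to a bound that holds with very high probability.

\begin{lemma}\label{L:cover}
For each $\ep>0$ there is $c>0$ such that, for all large $u$,
\[
P\bigl(Q(0,u)\not\subseteq B_{(1+\ep)L(u)}\bigr)\le\e^{-cu^\Delta}.
\]
\end{lemma}

\begin{proof}
Let $\ep$ be small. We first show that, outside an event of probability $\e^{-cu^\Delta}$,
\begin{equation}\label{E:up}
B_{(1+\ep)L(u)}\text{ contains at least }\e^{d(1-\ep)u}\text{ sites of norm at most }3\e^u.
\end{equation}
Put $u_j:=\gamma^ju$. By Lemma~\ref{L:crude} we can fix $k$ so that $Q(0,u_k)$ is covered by time $\frac\ep2L(u)$, outside an event of the stated probability. Suppose that at some time $\e^{d(1-\ep)u_{j+1}}$ sites of norm at most $3\e^{u_{j+1}}$ have been reached. Apply Proposition~\ref{P:seed}(I) with a single type at scale $u_j$, with
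\[
\nu:=(1-\gamma-\gamma\ep)u_j,\qquad w:=\gamma u_j
\]
and with $(1-\gamma)\ep$ in place of $\ep$. Alternative (B) is impossible. So, after a further time $1+2^{-j-1}L(u)$, at least $\e^{d(1-\ep)u_j}$ sites of norm at most $3\e^{u_j}$ have been reached. Doing this for $j=k-1,\dots,0$ proves \eqref{E:up}.

Let $x\in Q(0,u)$. Use \eqref{E:up} at scale $u':=(1+2\ep)\gamma u$, forward from $0$ and backward from $x$, leaving a unit time interval in between. The two sets intersect, or arrows between them occur at rate at least $c\,\e^{2d(1-\ep)u'-su}\ge c\,\e^{s\ep u/2}$. So $T(x)\le2(1+\ep)L(u')+1=(1+O(\ep))L(u)$ outside an event of probability $\e^{-cu^\Delta}$. As $\Delta>1$, a union bound over $x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
Set $\phi(r):=L(\log r)(\log r)^{-\Delta}$. The stated properties of $\phi$ hold because $L$ is a scale function. Lemma~\ref{L:cover} gives the upper bound on $T(x)$. For $t:=L((1-\ep)\log|x|)$, \eqref{E:tail} and \eqref{E:H} give $P(T(x)\le t)=p_t(x,|x|)\to0$.
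\end{proof}

In particular, $\lc=\lc(L)$. Writing $\sigma(\lambda):=\max_{t>0}v(\lambda t)/v(t)$, we have
\begin{equation}\label{E:sigma}
\lambda>\lc\iff\sigma(\lambda)>\rho\qquad\text{and}\qquad\lambda<\lc\iff\sigma(\lambda)<\rho.
\end{equation}

\section{Proof of Theorem~\ref{thm-2}: coexistence}
\noindent
We now carry out the strategy behind \eqref{E:crit}. It works for either type, whatever the other type does.

\begin{proposition}\label{P:surv}
Suppose that $\lambda_i>\lc$ and fix $N\ge2$. Consider initial states with at most $N$ occupied sites in which some site of type $i$ is at distance at least $r$ from all sites of type~$\bar\imath$. Uniformly over these,
\[
P\Bigl(\limsup_{t\to\infty}\frac{m_i(t)}{v(2t)}>\kappa\Bigr)\,\underset{r\to\infty}\longrightarrow\,1.
\]
\end{proposition}

\begin{proof}
By \eqref{E:sigma} there is $t_0$ with $v(\lambda_it_0)>\kappa v(4t_0)$. Put $t_k:=2^kt_0$ and $u_k:=(1+2\ep)v(t_k)$. Choose $\ep\in(0,1/4)$ so small that $\ep+(\kappa+\ep)/\gamma\le1$ and
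\begin{equation}\label{E:room}
(\kappa+\ep)u_{k+2}\le(1-\ep)v(\lambda_it_k).
\end{equation}
By scaling, \eqref{E:room} does not depend on $k$. Let $A_k$ be the event $\{m_i(t_k)\ge(\kappa+\ep)u_{k+1}\}$.

On $A_k$, apply Proposition~\ref{P:seed}(I) at time $t_k$ with $u:=u_{k+1}$, $\nu:=\ep u$ and $w:=(\kappa+\ep)u_{k+2}$. By \eqref{E:room} and convexity, $1+L(w)/\lambda_i\le t_k$ for large $k$. So (A) implies $A_{k+1}$, while (B) implies $\#\Gamma^{\bar\imath}_{t_{k+1}}\ge\e^{d(1-\ep)u_{k+1}}$. Since $(1-\ep)(1+2\ep)>1$, \eqref{E:Gamma} and Proposition~\ref{P:mean} give
\[
P(A_k\smallsetminus A_{k+1})\le\exp\{-\e^{cu_k}\}+N\e^{-cu_k}
\]
for large $k$, uniformly in the initial state. The right side is summable in $k$, and the event in the statement occurs if all but finitely many $A_k$ do.

It remains to bound $P(A_k)$ for one large $k$. Let $x$ be the distant site of type $i$. By Lemma~\ref{L:cover} and \eqref{E:room}, the set reached from $(x,0)$ by time $t_k$ along $\lambda_i$-paths has at least $\e^{d(\kappa+\ep)u_{k+1}}$ sites, with probability tending to one as $k\to\infty$. For fixed $k$, this set is disjoint from $\Gamma^{\bar\imath}_{t_k}$ with probability tending to one as $r\to\infty$. When it is, it lies in $\xi^i_{t_k}$. We conclude by letting $r\to\infty$ and then $k\to\infty$.
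\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-2}(1)]
Proposition~\ref{P:surv} applies to both types, so $P_x(\CC)\to1$. Given any initial state with both types, choose sites $x_1,x_2$ far from each other and from $\xi_0$. With positive probability, the first two transitions give $x_1$ type~1 and $x_2$ type~2. By the strong Markov property and Proposition~\ref{P:surv} with $N:=\#\xi_0+2$, coexistence then has positive probability.
\end{proof}

\section{Proof of Theorem~\ref{thm-2}: extinction}

\subsection{Key propositions and preliminaries}
Fix an initial state with both types. We say that type~1 \emph{leads} if
\begin{equation}\label{E:lead}
\limsup_{t\to\infty}\frac{m_1(t)}{v(2\lambda t)}>\kappa.
\end{equation}
The second half of Theorem~\ref{thm-2} rests on two statements.

\begin{proposition}\label{P:dies}
Let $\lambda<\lc$. Almost surely, if type~1 leads, then $\xi^2_\infty$ is finite.
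\end{proposition}

\begin{proposition}\label{P:HP}
Let $\lambda'<\lambda\le1$. Almost surely, if $\xi^1_\infty$ is infinite in the process with parameter $\lambda$, then type~1 leads in the process with parameter $\lambda'$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-2}(2)]
As $\lambda_1=1>\lc$, Proposition~\ref{P:surv} shows that type~1 leads with $P_x$-probability tending to one. So $P_x(\CC)\to0$ by Proposition~\ref{P:dies}.

Next, write $\CC_\lambda$ for coexistence at parameter $\lambda$ in the graphical construction. The two propositions give $P(\CC_\lambda\cap\CC_{\lambda'})=0$ whenever $\lambda'<\lambda<\lc$. Hence $P(\CC_\lambda)>0$ for at most countably many $\lambda<\lc$. Let $\Sigma$ be the union of these exceptional sets over the countably many initial states.
\end{proof}

We need some almost sure estimates. Markov's inequality and the Borel--Cantelli lemma at integer times, applied to \eqref{E:Gamma} and \eqref{E:local}, show that almost surely, for each $\ep>0$ and all large $t$,
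\begin{equation}\label{E:as}
\#\Gamma^i_t\le\e^{d(1+\ep)v(\lambda_it)},\qquad\#\bigl[\Gamma^1_t\smallsetminus Q(0,(1+\ep)v(t))\bigr]\le\e^{d(1-\kappa\ep/2)v(t)}.
\end{equation}

\begin{lemma}\label{L:as}
Almost surely, the following holds for each small rational $\ep>0$ and all large $u$. Let $0\le t\le\e^u$, $z\in Q(0,u\log u)$, $\ep u\le w\le(1-\ep)u$ and $t':=t+L(w)$.
\begin{enumerate}
\item[(a)] If $\ep u\le\nu\le u-w$, $m_1(t)\ge\nu+\kappa u$ and $v(\lambda t')\le(1-\ep)u$, then $m_1(t')\ge\nu+w-\ep u$.
\item[(b)] If $\#[\xi^1_t\cap Q(z,u/\gamma)]\ge\e^{d(1+\ep)u}$, then either $\#[\xi^1_{t'}\cap Q(z,u)]\ge\e^{dw}$, or else $v(\lambda t')>(1-\ep)u$ and $\#[\xi_{t'}\cap Q(z,u)]\ge\e^{d(1-\ep)u}$.
\item[(c)] If $\xi_t$ meets $Q(z,u)$, then $z$ is occupied at time $t+(1+\ep)L(u)/\lambda$.
\item[(d)] If $\#[\xi_t\cap Q(z,u)]\ge\e^{d(1-\ep)u}$, then $\xi_{t+2}$ meets $Q(z,(\kappa+2\ep)u)$.
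\end{enumerate}
\end{lemma}

\begin{proof}
For $u$ in a unit interval there are $\e^{O(u\log u)}$ choices of $z$ and of the rounded values of $t,u,\nu,w$. By the Borel--Cantelli lemma it suffices to bound the failure probability for each choice by $\e^{-cu^\Delta}$.

For (a) and (b), apply Proposition~\ref{P:seed} at time $\lceil t\rceil$, in case (I) and (II) respectively, with parameters $\ep/2$, $\lfloor u\rfloor$, $\lfloor\nu\rfloor$ and $\lfloor w\rfloor-1$. In (b) take $\nu:=\ep u$. For large $u$ the conclusion refers to a time before $t'$, and the loss from rounding is less than $\ep u/2$. By \eqref{E:as}, alternative (B) forces $v(\lambda t')>(1-\ep)u$.

A $\lambda$-path that starts at an occupied site ends at an occupied site, so (c) follows from Lemma~\ref{L:cover}. In (d), if the smaller cube is vacant at time $\lceil t\rceil$, then $\lambda$-arrows enter it from $\xi_{\lceil t\rceil}$ at rate at least $c\,\e^{d(1+\kappa+\ep)u-su}=c\,\e^{d\ep u}$. Rounding the scales of the two cubes changes only $c$.
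\end{proof}

We say that space is \emph{filled at speed} $a>0$ if $Q(0,(1-\ep)v(at))\subseteq\xi_t$ for each $\ep>0$ and all large $t$. By Lemma~\ref{L:as}(c), space is almost surely filled at speed $\lambda$. A type that keeps growing must stay outside the filled region, and this constrains its size. Put $D_t:=\#(\xi^i_t\smallsetminus\xi^i_{t-1})$, and call an integer $t\ge1$ a \emph{record time} of type $i$ if $D_t\ge\max\{1,D_1,\dots,D_{t-1}\}$.

\begin{lemma}\label{L:record}
Almost surely, if space is filled at speed $a$ and $\xi^i_\infty$ is infinite, then type $i$ has infinitely many record times. Moreover, to each large record time $t$ there corresponds a record time $\tau\le t$ such that, as $t\to\infty$, the ratio $\tau/t$ stays bounded away from zero and
\begin{equation}\label{E:R}
\begin{aligned}
m_i(\tau)&\ge\kappa v(at)-o(v(t)),\\
m_i(t)&\le m_i(\tau)-\kappa v(at)+v\bigl(\lambda_i(t-\tau)\bigr)+o(v(t)).
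\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Fix integers $1\le\tau\le t$ and $0\le j,k\le t$. Consider the arrows in $(\tau-1,\tau]$ of length at least $\e^j$ such that, just before the arrow, its tail has type $i$ and type $i$ has at most $\e^{dk}$ sites. Let $X$ be their number. Let $X'$ be the sum, over these arrows, of the number of sites reached from the head by time $t$ along $\lambda_i$-paths starting at the time of the arrow. By the Mecke formula,
\[
EX\le C\e^{d(k-\kappa j)},\qquad EX'\le C\e^{d(k-\kappa j)}V\bigl(\lambda_i(t-\tau+1)\bigr).
\]
By the Borel--Cantelli lemma, for all large $t$ and all $\tau,j,k$, neither variable exceeds $t^5$ times its bound. By \eqref{E:hops} and \eqref{E:as}, for large $t$ all paths from $\xi_0$ in $(0,t]$ have at most $8t$ arrows, and $m_i(t)\le t$.

Let $t$ be large with $D_t\ge1$. The sites counted by $D_t$ were vacant at time $t-1$, so their norms are at least $\e^{(1-o(1))v(at)}$. The path along which such a site was infected thus contains an arrow of length at least $\e^j$, for an integer $j=(1-o(1))v(at)$. Choose $\tau$ so that at least $D_t/t$ of these sites have such an arrow in $(\tau-1,\tau]$, and put $k:=\lceil m_i(\tau)\rceil$. Then $X\ge1$ and $X'\ge D_t/t$. By Proposition~\ref{P:mean}, this gives \eqref{E:R} with $\frac1d\log D_t$ in place of $m_i(t)$.

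The first line of \eqref{E:R} shows that $D_t$ is unbounded, so there are infinitely many record times. If $\tau'$ is the last record time not exceeding $\tau$, then $\#\xi^i_\tau\le\#\xi_0+\tau D_{\tau'}$. So $m_i(\tau')\ge m_i(\tau)-O(\log t)$, and we may replace $\tau$ by $\tau'$. For the same reason $m_i(t)\le\frac1d\log D_t+O(\log t)$ when $t$ is a record time. Finally, the first line of \eqref{E:R} and \eqref{E:as} bound $\tau/t$ from below.
\end{proof}

\subsection{Proof of Proposition~\ref{P:dies}}
We first show that a leading fast type attains its full speed, and then that it leaves no holes in which the slow type could persist.

\begin{lemma}\label{L:takeover}
Let $\lambda<1$. Almost surely, if type~1 leads, then $m_1(t)/v(t)\to1$.
\end{lemma}

\begin{proof}
For $\mu\in(\kappa,\gamma]$, call $u$ a \emph{$\mu$-scale} if $m_1(L(u)/(2\lambda))\ge\mu u$. By \eqref{E:lead} there are arbitrarily large $\mu$-scales for some such $\mu$. We claim that for each $\mu$ and each sufficiently small rational $\ep$ there is $j_\ep$ such that every large $\mu$-scale $u_0$ satisfies, with $u_j:=\gamma^{-j}u_0$,
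\begin{equation}\label{E:full}
\forall j\ge j_\ep\colon\quad m_1\bigl((1+\ep)L(u_j)\bigr)\ge\Bigl(1-\frac{2\ep}{1-\gamma}\Bigr)u_j.
\end{equation}
To see this, set $t_0:=L(u_0)/(2\lambda)$, $\mu_0:=\mu$ and
\[
t_{j+1}:=t_j+L(\gamma u_j),\qquad\mu_{j+1}:=\gamma(\mu_j+1-\gamma-\ep).
\]
Then $\mu_j$ converges monotonically to $\gamma(1-\frac\ep{1-\gamma})$, so it stays in $[\kappa+\ep,\gamma]$ for small $\ep$. Also $t_{j+1}=t_0+L(u_j)-\frac12L(u_0)$, which gives $\lambda t_{j+1}\le\frac{1+\lambda}2L(u_j)$. Hence $v(\lambda t_{j+1})\le(1-\ep)u_j$ for small $\ep$. Lemma~\ref{L:as}(a) at scale $u_j$, with $\nu:=(\mu_j-\kappa)u_j$ and $w:=\gamma u_j$, shows by induction that $m_1(t_j)\ge\mu_ju_j$ for all $j$. As $t_{j+1}\le(1+2^{-j}/\lambda)L(u_j)$, we get \eqref{E:full}.

Now fix $\mu'\in(\kappa,\gamma^2)$, which is possible since $\rho<1$. For small $\ep$, \eqref{E:full} implies that every $u\in[u_j/\gamma,u_j/\gamma^2]$ with $j\ge j_\ep$ is a $\mu'$-scale. So all large $u$ are $\mu'$-scales. Applying the claim again with $\mu'$ shows that the inequality in \eqref{E:full} holds for all large $u$ in place of $u_j$. Letting $\ep\downarrow0$ gives $\liminf m_1(t)/v(t)\ge1$. The upper bound is in \eqref{E:as}.
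\end{proof}

\begin{lemma}\label{L:holes}
Let $\lambda<1$ and define $a$ by $1/a:=1+\max\{0,\rho/4-\lambda/2\}$. Almost surely, if type~1 leads, then space is filled at speed $a$.
\end{lemma}

\begin{proof}
Fix a large integer $k$ and a small rational $\ep$. The constants implicit in $O(\ep)$ below depend on neither. Let $u$ be large, $y\in Q(0,u-1)$ and $u_j:=\gamma^ju$. Put $t_0:=L((1+2\ep)u_1)$ and $t_j:=t_{j-1}+L((1+\ep)u_{j+1})$, so that
\[
t_j=\bigl(1-2^{-j-1}+O(\ep)\bigr)L(u).
\]
Consider the statement
\begin{equation}\label{E:down}
\#\bigl[\xi^1_{t_j}\cap Q(y,u_j)\bigr]\ge\e^{d(1+\ep)u_{j+1}}.
\end{equation}
It holds for $j=0$ by Lemma~\ref{L:takeover} and the second bound in \eqref{E:as}. If it holds for $j=k$, then Lemma~\ref{L:as}(c) shows that $y$ is occupied by time $(1+2^{1-k}/\lambda+O(\ep))L(u)$.

Otherwise let $j\in\{1,\dots,k\}$ be the first index for which \eqref{E:down} fails. Lemma~\ref{L:as}(b) at scale $u_j$, with $w:=(1+\ep)u_{j+1}$, gives
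\[
v(\lambda t_j)>(1-\ep)u_j\quad\text{and}\quad\#\bigl[\xi_{t_j}\cap Q(y,u_j)\bigr]\ge\e^{d(1-\ep)u_j}.
\]
The first inequality implies $2^{-j}\le(1+O(\ep))\lambda$. By the second one and Lemma~\ref{L:as}(d,c), the site $y$ is occupied by time
\[
t_j+2+\frac{1+\ep}\lambda L\bigl((\kappa+2\ep)u_j\bigr).
\]
Convexity gives $L(\kappa u_j)=2^{-j-2}L(\rho u)\le2^{-j-2}\rho L(u)$. So this time is at most
\[
\Bigl[1+2^{-j}\Bigl(\frac\rho{4\lambda}-\frac12\Bigr)+O(\ep)\Bigr]L(u)\le\Bigl[\frac1a+O(\ep)\Bigr]L(u).
\]
Both bounds hold simultaneously for all $y$. As $k$ and $\ep$ were arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:dies}]
Let $a$ be as in Lemma~\ref{L:holes}. If $\lambda\ge\rho/2$, then $\lambda/a=\lambda<\lc$. If $\lambda<\rho/2$, then $\lambda/a\le\rho/2<\kappa/\gamma\le\lc$ by \eqref{E:bounds}. In both cases $\sigma:=\sigma(\lambda/a)<\rho$ by \eqref{E:sigma}.

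Suppose that type~1 leads and $\xi^2_\infty$ is infinite. Then Lemma~\ref{L:record} applies to type~2 with speed $a$. Let $\mu$ be the limes superior of $m_2(t)/v(at)$ along its record times. By \eqref{E:as}, $\mu\le\sigma$. Choose record times along which this ratio tends to $\mu$ and $v(a\tau)/v(at)$ tends to some $x\in(0,1]$. By \eqref{E:conc},
\[
v\bigl(\lambda(t-\tau)\bigr)\le\sigma\,v\bigl(a(t-\tau)\bigr)\le\sigma\bigl[2\gamma v(at)-v(a\tau)\bigr].
\]
So \eqref{E:R} gives $\mu x\ge\kappa$ and $\mu\le\mu x-\kappa+\sigma(2\gamma-x)$. The last expression is non-increasing in $x$, and we may replace $x$ by $\kappa/\mu$. The result is
\[
0<\mu^2\le\sigma(2\gamma\mu-\kappa)<\rho(2\gamma\mu-\kappa)=\mu^2-(\mu-\gamma\rho)^2,
\]
a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{P:HP}}
Survival at parameter $\lambda$ produces a solution of \eqref{E:chain}. Lemma~\ref{L:unstable} turns it into a schedule of jumps that takes the lead at parameter~$\lambda'$.

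\begin{proof}[Proof of Proposition~\ref{P:HP}]
Choose $\delta\in(0,1/2)$ with $(1+2\delta)\lambda'<\lambda$, and let $N$ be as in Lemma~\ref{L:unstable}. Write $m_1$ and $m_1'$ for the quantities in the two processes. By Lemma~\ref{L:mono}(1), $m_1'\ge m_1$.

Suppose that $\xi^1_\infty$ is infinite at parameter $\lambda$. Applying Lemma~\ref{L:record} $N$ times with $i=1$ and $a=\lambda$, we find arbitrarily large record times $\tau_0\le\dots\le\tau_N$ such that $\tau_0/\tau_N$ is bounded below and consecutive pairs obey \eqref{E:R}. Let $n:=\lfloor\log_2\tau_0\rfloor$. By \eqref{E:as} we may pass to a subsequence along which
\[
2^{-n}\lambda\tau_k\to x_k\quad\text{and}\quad\gamma^nm_1(\tau_k)\to b_k,\qquad k=0,\dots,N.
\]
The limits obey \eqref{E:chain} with $\beta:=1/\lambda$. Take $Y_{-1},\dots,Y_K$ from Lemma~\ref{L:unstable} and put
\[
\theta_k:=Y_{k-1}/\lambda,\qquad U_k:=v\bigl(Y_k/(1+2\delta)\bigr),\qquad W_k:=\kappa v(Y_{k+1}).
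\]
Then $2^{-n}\tau_0\to\theta_0$ and $\kappa U_0<b_0$. For $0\le k<K$ we have
\[
\kappa U_{k+1}<W_k<U_k,\qquad L(W_k)\le\theta_{k+1}-\theta_k,\qquad v(\lambda'\theta_{k+1})<U_k.
\]
Here $W_k<U_k$ holds because $W_k\le(\kappa/\gamma)v(Y_k)<\gamma v(Y_k)=v(Y_k/2)$.

Fix a rational $\ep$ that is small compared with the gaps in these finitely many strict inequalities. For $k=0,\dots,K-1$ in turn, apply Lemma~\ref{L:as}(a) at parameter $\lambda'$ with $u:=\gamma^{-n}U_k$, $\nu:=\ep u$ and $w:=\gamma^{-n}W_k$. For large $n$ in the subsequence this yields
\[
m_1'\bigl(\tau_0+2^n(\theta_k-\theta_0)\bigr)\ge(\kappa+\ep)\gamma^{-n}U_k,\qquad k=0,\dots,K.
\]
Since $Y_K=2Y_{K-1}$, we have $v(2\lambda'\theta_K)=v(\lambda'Y_K/\lambda)<U_K$. The case $k=K$ therefore gives \eqref{E:lead} at parameter $\lambda'$.
\end{proof}

\section{Proof of Theorem~\ref{thm-3}}
\noindent
It remains to compute the scale function in the spread-out limit. Put $\ell:=\log R$ and $A:=\kappa/(2-2\gamma)$. Constants in this section do not depend on $R$. We have $J\le CR^{-d}$, we may take $C_0=CR^{s-d}$ in \eqref{E:J}, and $J(x)\ge cR^{s-d}r^{-s}$ whenever $0<|x|\le r$ and $r\ge R$.

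\begin{lemma}\label{L:spread}
As $R\to\infty$, we have $v(xd\ell)/\ell\to x+A$ uniformly in $x\in[\frac12,1]$.
\end{lemma}

\begin{proof}
Iterating \eqref{E:subadd} in \eqref{E:v} and using $\bar f(t)\le t/d$, we get
\[
v(xd\ell)\le x\ell+\frac{s-d}s\,\ell\sum_{n\ge1}\gamma^n+O(\log\ell)=(x+A)\ell+O(\log\ell).
\]
Since $\gamma(1+A)=\frac12+A$ and $v$ is concave, it suffices to prove the matching lower bound for $x=1$.

Fix $\ep\in(0,\kappa/2)$. Let $\pi_k$ be the probability that paths from $(0,0)$ inside $Q(0,u_k)$ reach at least $\e^{db_k}$ sites by time $t_k$, where $t_0:=d\ell$, $u_0:=(1+\ep)\ell$, $b_0:=(1-\ep)\ell$ and
\[
t_{k+1}:=2t_k+1,\qquad2\gamma u_{k+1}:=\kappa\ell+b_k+u_k,\qquad b_{k+1}:=b_k+u_{k+1}-u_k-C_1.
\]
Here $C_1$ is a large constant. Then $u_k-b_k=2\ep\ell+C_1k$ and
\begin{equation}\label{E:uk}
\gamma^ku_k=u_0+\sum_{j<k}\gamma^j\bigl[(\kappa/2-\ep)\ell-C_1j/2\bigr].
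\end{equation}
In particular, $u_{k+1}-u_k\ge c\gamma^{-k}\ell$ for all $k$ once $R$ is large.

To bound $\pi_0$, keep only arrows of length at most $R^{1+\ep/2}$. As long as fewer than $\e^{db_0}$ sites have been reached, each of them adds new sites at rate $1-o(1)$. Comparison with a Yule process shows that $\e^{db_0}$ sites are reached by time $t_0$ with probability tending to one. By \eqref{E:hops}, the paths stay in $Q(0,u_0)$ with probability tending to one. Thus $\pi_0\to1$.

Suppose that $\pi_k\ge1/2$ and that the event defining $\pi_k$ occurs. Choose $c\,\e^{d(u_{k+1}-u_k)}$ translates of $Q(0,u_k)$ whose $\e^{u_k}$-neighborhoods are disjoint subsets of $Q(0,u_{k+1})$. Each translate receives arrows from the sites already reached at rate at least
\[
cR^{s-d}\e^{d(b_k+u_k)-su_{k+1}}=c.
\]
So, independently and with probability bounded below, each receives an arrow in $(t_k,t_k+1]$ from whose head $\e^{db_k}$ sites of the neighborhood are reached, inside it, by time $t_{k+1}$. For large $C_1$, Chernoff's bound gives
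\[
\pi_{k+1}\ge\pi_k-\exp\bigl\{-c\,\e^{d(u_{k+1}-u_k)}\bigr\}.
\]
Hence $\pi_k\ge1/2$ for all $k$ when $R$ is large. As $t_k\le2^k(d\ell+1)$, Proposition~\ref{P:mean} and \eqref{E:uk} give
\[
v(d\ell+1)\ge\lim_{k\to\infty}\gamma^kb_k\ge\bigl(1+A-O(\ep)\bigr)\ell-C.
\]
By concavity $v(d\ell)\ge\frac{d\ell}{d\ell+1}v(d\ell+1)$, and $\ep$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-3}]
By Lemma~\ref{L:spread}, the scale functions $u\mapsto L(u\,v(d\ell))/(d\ell)$ converge uniformly on $[\gamma,1]$ to an affine function. By scaling they converge to $L_\infty$ locally uniformly on $(0,\infty)$. This rescaling does not change $\lc(L)$, so $\lc\to\lc(L_\infty)$. The choice $u=1/\rho$ and \eqref{E:bounds} show that $\lc(L_\infty)=1/L_\infty(1/\rho)$. Finally, strict convexity of $u^\Delta$ gives $L_\infty(1/\rho)>\rho^{-\Delta}$ unless $\rho$ is an integer power of $\gamma$.
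\end{proof}

\end{document}
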